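\documentclass[11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}
\newenvironment{claimproof}
  {\begin{proof}\renewcommand{\qedsymbol}{$\diamond$}}{\end{proof}}
\newcommand{\chidp}{\chi_{\mathrm{DP}}}
\newcommand{\Dmin}{\Delta_{\min}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\bx}{\mathbf{x}}

\begin{document}
\title{\bf DP-Colorings and Acyclic Sets\\ of Digraphs of Large Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Brooks-type theorem for DP-colorings of digraphs saves one color over the greedy bound. We show that almost all colors can be saved if there is no large complete subdigraph. If every vertex has in-degree or out-degree at most $\Delta$, and complete subdigraphs have at most $\omega$ vertices, then the DP-chromatic number is $O(\Delta\sqrt{\log(\omega\log\Delta)/\log\Delta})$. For digon-free digraphs only linear bounds were known, even for ordinary colorings. We also prove that a digon-free digraph with $n$ vertices and at most $dn$ arcs has an acyclic set of size at least $n\log d/(18d)$. This is a conjecture of Aharoni, Berger and Kfir, up to the constant. It implies the bound $O(\Delta/\log\Delta)$ conjectured by Erd\H{o}s and Neumann-Lara for fractional colorings, and also for list-colorings of digraphs of order at most $\exp(\Delta^{1-\varepsilon})$.
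\end{abstract}

\section{Introduction}

Following Neumann-Lara \cite{NL}, the chromatic number $\chi(D)$ of a digraph $D$, often called its dichromatic number, is the least number of acyclic sets that cover $V(D)$. Its list version and its DP version satisfy $\chi(D)\le\chi_\ell(D)\le\chidp(D)$. DP-colorings are due to Dvo\v{r}\'ak and Postle \cite{DP}, and they were carried over to digraphs by Bang-Jensen, Bellitto, Schweser and Stiebitz \cite{BBSS}. The main theorem of \cite{BBSS} lists the minimal uncolorable covers that offer at least $\max\{d^+_D(v),d^-_D(v)\}$ colors at each vertex $v$. In terms of the digraph alone it says the following.

\begin{theorem}[Bang-Jensen, Bellitto, Schweser and Stiebitz]\label{thm:bbss}
Let $D$ be a connected digraph and let $f(v)=\max\{d^+_D(v),d^-_D(v)\}$. Then $D$ fails to be DP-$f$-colorable exactly when each of its blocks is a directed cycle, a bidirected cycle or a complete digraph.
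\end{theorem}

Thus, with few exceptions, one can use one color less than the greedy algorithm does. For digraphs without digons much more should be true. Let $\Delta(D)$ be the maximum total degree of $D$, and put
\[
\tilde\Delta(D)=\max_v\sqrt{d^+_D(v)d^-_D(v)},\qquad
\Dmin(D)=\max_v\min\{d^+_D(v),d^-_D(v)\}.
\]
Then $\Dmin(D)\le\tilde\Delta(D)\le\Delta(D)/2$. The central problem goes back to \cite{Erd}.

\begin{conjecture}[Erd\H{o}s and Neumann-Lara]\label{conj:enl}
If $D$ is a digon-free digraph with $\Delta(D)\le\Delta$, then $\chi(D)=O(\Delta/\log\Delta)$.
\end{conjecture}

Harutyunyan and Mohar \cite{HM} proved that $\chi(D)\le(1-e^{-13})\tilde\Delta(D)$ if $D$ is digon-free and $\tilde\Delta(D)$ is large, and they conjectured the bound $\lceil\tilde\Delta(D)/2\rceil+1$. Bensmail, Harutyunyan and Le \cite{BHL} obtained $\chi_\ell(D)\le(1-e^{-18})\tilde\Delta(D)$ under the same assumptions. Whether a bound of this kind holds for $\chidp$ was asked in \cite{BBSS}. For $\chi$ the constant was lowered by Golowich \cite{Gol}, and the best bounds that we know of come from \cite{KP}.

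\begin{theorem}[Kawarabayashi and Picasarri-Arrieta]
Every digon-free digraph $D$ satisfies $\chi(D)\le\frac13\Delta(D)+2$ and $\chi(D)\le\frac{\sqrt2}{2}\tilde\Delta(D)+2$.
\end{theorem}

The same paper contains a Reed-type bound for digraphs with digons. In terms of the smallest of the three degree parameters, Picasarri-Arrieta \cite{PA} showed that $\chi(D)\le\max\{2,\Dmin(D)\}$ if $D$ is digon-free. All these bounds are linear in the degree. For undirected graphs without a fixed complete subgraph, the bound $\chidp=O(\Delta/\log\Delta)$ was recently obtained by OpenAI \cite{OA2}. That result does not settle Conjecture~\ref{conj:enl}, since a digon-free digraph may have any underlying graph, a complete one included.

In Section~\ref{sec:dp} we lower the number of colors in Theorem~\ref{thm:bbss} by an unbounded factor for digraphs of large degree whose complete subdigraphs have order $\Delta^{o(1)}$ (see Theorem~\ref{thm:dp}). For a digon-free digraph $D$ with $\Dmin(D)\le\Delta$ the result is
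\[
\chidp(D)=O\left(\Delta\sqrt{\frac{\log\log\Delta}{\log\Delta}}\right).
\]
This answers the question from \cite{BBSS} and proves the conjecture of Harutyunyan and Mohar for large $\tilde\Delta(D)$.

In Section~\ref{sec:acyclic} we obtain the full logarithmic factor for a single color class. Aharoni, Berger and Kfir \cite{ABK} conjectured that a digon-free digraph with $n$ vertices and $dn$ arcs has an acyclic set of size at least $(1+o(1))\,n\log_2 d/d$. We prove this up to a constant factor (see Theorem~\ref{thm:acyclic}). From it we deduce the fractional version of Conjecture~\ref{conj:enl}, and the conjecture itself, for lists, when $|D|\le\exp(\Delta^{1-\varepsilon})$ (see Corollary~\ref{cor:frac} and Theorem~\ref{thm:list}). We do not prove Conjecture~\ref{conj:enl} for digraphs of arbitrary order.

\section{Basic Terminology}

Our notation is that of \cite{BBSS}. Digraphs are finite and have neither loops nor parallel arcs. A \textbf{digon} consists of two opposite arcs, and a digraph is \textbf{complete} if any two of its vertices are joined by a digon. We write $|D|$ for the order of $D$ and $\omega(D)$ for the largest order of a complete subdigraph. The \textbf{total degree} of $v$ is $d_D(v)=d_D^+(v)+d_D^-(v)$, and $N_D(v)$ is the set of all in- and out-neighbors of $v$. Distances are measured in the underlying graph. A vertex set is \textbf{acyclic} if it induces no directed cycle, and $\alpha(D)$ is the largest size of an acyclic set. Logarithms without a base are natural.

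A \textbf{cover} of $D$ is a pair $(X,H)$, where $H$ is a digraph whose vertex set is partitioned into sets $X_v$ with $v\in V(D)$. For each arc $uv$ of $D$, the arcs of $H$ from $X_u$ to $X_v$ form a possibly empty matching, and $H$ has no further arcs. The vertices of $H$ are the \textbf{colors}. A \textbf{partial transversal} contains at most one color from each $X_v$, and a \textbf{transversal} contains exactly one. The digraph $D$ is \textbf{DP-$f$-colorable} if every cover with $|X_v|\ge f(v)$ for all $v$ has an acyclic transversal. The least integer $k$ for which this holds with $f\equiv k$ is the \textbf{DP-chromatic number} $\chidp(D)$.

An acyclic set of colors stays acyclic if we add a color that has no out-neighbor in it. Hence $D$ is DP-$f$-colorable whenever $f(v)>d_D^+(v)$ for all $v$. We call this the \textbf{greedy bound}.

Besides the theorems of Tur\'an and Chernoff we use the following form of the \textbf{Local Lemma} (see \cite[Section~5.1]{AS}). Let $E_v$, for $v$ in a finite set $V$, be events. Suppose that for each $v$ there is a set $B_v\subseteq V$ with $v\in B_v$ and $|B_v|\le b$ such that the probability of $E_v$ is at most $p$, conditioned on the non-occurrence of any family of events $E_u$ with $u\notin B_v$. If $4pb\le1$, then with positive probability no $E_v$ occurs.

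\section{DP-Colorings of digraphs without large complete subdigraphs}\label{sec:dp}

\subsection{A Sublinear Bound}

For integers $\Delta\ge3$ and $\omega\ge1$ let
\[
\rho(\Delta,\omega)=\sqrt{\frac{\log(\omega\log\Delta)}{\log\Delta}} .
\]

\begin{theorem}\label{thm:dp}
There is an absolute constant $C$ with the following property. Let $\Delta\ge3$ and $\omega\ge1$ be integers, let $\rho=\rho(\Delta,\omega)$, and let $D$ be a digraph with $\omega(D)\le\omega$.
\begin{itemize}
\item[\upshape(a)] If $\Delta(D)\le\Delta$, then $D$ is DP-$f$-colorable for $f(v)=C\bigl(\rho\, d_D(v)+\Delta^{24/25}\bigr)$.
\item[\upshape(b)] If $\Dmin(D)\le\Delta$, then $\chidp(D)\le C\rho\Delta$.
\end{itemize}
\end{theorem}

For undirected graphs, a gain of order $\sqrt{\log\Delta/\log\omega}$ was found by Bansal, Gupta and Guruganesh \cite{BGG} for independent sets, and by Bonamy, Kelly, Nelson and Postle \cite{BKNP} for colorings; see also \cite{DKPS}. Like these papers, we use Shearer's idea \cite{She} of resampling a neighborhood. The frame of the proof, a random partial coloring that is completed greedily, is taken from Molloy \cite{Mol} and Bernshteyn \cite{Ber}.

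The new difficulty is that acyclicity is not a local condition. Two colors that can each be added to a partial coloring may together close a long cycle, even if they are not adjacent. We shall therefore attach to each chosen color an interval that marks its place in a topological order, and we make short intervals expensive.

Two propositions are needed. The first is a Ramsey-type count.

\begin{proposition}\label{prop:ramsey}
Let $s\ge0$ and $\omega\ge1$ be integers and let $r=(4\omega)^s$. A digraph $F$ of order $N\ge r$ with $\omega(F)\le\omega$ has at least $(N/r)^s$ acyclic sets of size $s$.
\end{proposition}

\begin{proof}
We first find one such set by induction on $s$, the case $s=0$ being trivial. Apply Tur\'an's theorem to the graph whose edges are the digons of $F$. It gives a vertex $y$ and at least $N/\omega-1\ge N/(2\omega)$ other vertices that are not joined to $y$ by a digon. At least half of them form a set that contains no in-neighbor of $y$ or no out-neighbor of $y$. This set has at least $(4\omega)^{s-1}$ elements, so it contains an acyclic set of size $s-1$, to which we add $y$.

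It follows that any $r$ vertices of $F$ include an acyclic set of size $s$. By double counting, there are at least $\binom Ns/\binom rs\ge(N/r)^s$ such sets.
\end{proof}

The second proposition replaces $\Dmin$ by the total degree, at the price of a few digons.

\begin{proposition}\label{prop:levels}
Let $\Delta\ge1$ and let $D$ be a digraph with $\Dmin(D)\le\Delta$. Then there is a digraph $D'$ with
\[
\Delta(D')\le10\Delta,\qquad \omega(D')\le2\omega(D)(\log_2\Delta+3),\qquad \chidp(D)\le\chidp(D').
\]
\end{proposition}

\begin{proof}
Let $V^+$ be the set of vertices of out-degree at most $\Delta$, and let $V^-=V(D)\setminus V^+$. For $v\in V^+$ let $w_j(v)$ be the number of directed walks of length $j$ in $D[V^+]$ that end in $v$. As $w_j(v)\le|D|\Delta^j$, the sum $\pi(v)=\sum_{j\ge0}(2\Delta)^{-j}w_j(v)$ is finite, and
\[
\pi(v)=1+\frac1{2\Delta}\sum_{u\in N^-_D(v)\cap V^+}\pi(u).
\]
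Call $\lfloor\log_2\pi(v)\rfloor$ the \textbf{level} of $v$. Consider the arcs $uv$ of $D[V^+]$ for which the level of $u$ is at least that of $v$. Each of them satisfies $\pi(v)/2<\pi(u)<2\Delta\pi(v)$. Hence at most $4\Delta$ of them end in a given vertex $v$, and the levels of their two ends differ by less than $\log_2\Delta+2$. The vertices of $V^-$ have in-degree at most $\Delta$, so we can define levels in $V^-$ in the same way after reversing all arcs.

Now partition $V(D)$ into an ordered list of classes: first the levels of $V^-$ in decreasing order, then the levels of $V^+$ in increasing order. An arc is \textbf{forward}, \textbf{internal} or \textbf{backward} according as it leads to a later class, to the same class or to an earlier class. Among the arcs that are not forward, at most $\Delta$ leave a given vertex of $V^+$ and at most $4\Delta$ enter it. The symmetric statement holds in $V^-$.

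Obtain $D'$ from $D$ by deleting the forward arcs and then extending each backward arc to a digon. Then $\Delta(D')\le10\Delta$. A complete subdigraph of $D'$ has at most $\omega(D)$ vertices in each class, and it meets at most $\log_2\Delta+3$ classes in each of $V^+$ and $V^-$. This gives the bound on $\omega(D')$.

Given a cover $(X,H)$ of $D$, delete the matchings that belong to forward arcs, and extend every arc in the matching of a backward arc to a digon. The result is a cover $(X,H')$ of $D'$. If $T$ is an acyclic transversal of $(X,H')$, then no arc of $H[T]$ belongs to a backward arc of $D$. A directed cycle in $H[T]$ would therefore stay within one class, where $H$ and $H'$ agree. Thus $T$ is acyclic in $H$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dp}}

Statement (b) follows by applying (a) to the digraph $D'$ of Proposition~\ref{prop:levels}. Indeed, we have $\rho(10\Delta,\lceil2\omega(\log_2\Delta+3)\rceil)=O(\rho)$ and $\Delta^{24/25}=O(\rho\Delta)$.

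To prove (a), put
\[
\omega_1=\lceil\omega\log\Delta\rceil
\qquad\text{and}\qquad
K=\left\lfloor\frac1{250}\sqrt{\frac{\log\Delta}{\log\omega_1}}\right\rfloor .
\]
If $K=0$, or if $\Delta$ is below a fixed constant, then $\rho$ is at least a positive constant, and the greedy bound gives (a) for large $C$. So assume that $K\ge1$ and that $\Delta$ is sufficiently large. Then $1/K=O(\rho)$, and it suffices to find an acyclic transversal of every cover $(X,H)$ with
\[
|X_v|=\bigl\lceil4d_D(v)/K+\Delta^{24/25}\bigr\rceil\qquad\text{for all }v\in V(D).
\]
We use the parameters
\begin{gather*}
s=250K,\qquad J=100K,\qquad r=(4\omega_1)^s,\qquad h=\Delta^{1/(20K)},\\
\gamma=\frac1{s\,h^{1/5}},\qquad \ell=\lceil\Delta^{3/5}\rceil,\qquad t=\lfloor\ell/4\rfloor .
\end{gather*}
Since $K\le\log\Delta\le\omega_1$, both $s$ and $4\omega_1$ are at most $\omega_1^2$. By the choice of $K$,
\begin{equation}\label{eq:par}
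8s^{J+1}r\le\omega_1^{750K}\le\Delta^{3/(250K)}\le h^{3/10}.
\end{equation}
In particular, $s\gamma=h^{-1/5}=\Delta^{-1/J}\le1/2$.

A \textbf{label} of \textbf{depth} $j\ge0$ is an interval $[a/s^j,(a+1)/s^j)$, where $a$ is an integer with $0\le a<s^j$. Its \textbf{weight} is $\gamma^j$. A \textbf{state} is a partial transversal $T$ together with a label for each of its colors, such that for every arc $xy$ of $H[T]$ the label of $x$ lies entirely to the left of the label of $y$. Note that $T$ is then acyclic. The weight of a state is the product of the weights of its labels. As $s\gamma<1$, the total weight of all states is finite, and we choose a random state with probability proportional to its weight.

A vertex $u$ is \textbf{blank} if $T\cap X_u=\varnothing$, and a color $x$ is \textbf{free} if $T\cap N_H(x)=\varnothing$. Let $E_v$ be the event that at least one of the following holds:
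\begin{itemize}
\item[(E1)] $X_v$ contains fewer than $\ell$ free colors;
\item[(E2)] $v$ has at least $t$ blank neighbors $u$ for which $X_u$ contains at least $\ell$ free colors.
\end{itemize}
Suppose that no $E_v$ occurs. Then every vertex has at least $\ell$ free colors and fewer than $t$ blank neighbors. Hence the blank vertices can be given free colors one after the other, each new color having no out-neighbor among the earlier ones. This extends $T$ to an acyclic transversal. So it remains to show that the events $E_v$ can all be avoided.

Fix a vertex $v$ and let $k=|X_v|$, so that $\Delta^{24/25}\le k\le5\Delta$. In the next three claims we condition on the part of the state that lies outside $\bigcup_{u\in N_D(v)}X_u$, and we consider only states that agree with this part.

Let $x\in X_v$ and let $\eta$ be a state in which $x$ is free. A \textbf{filling} of $(x,\eta)$ is a state that arises from $\eta$ by adding labeled colors from $N_H(x)$, possibly none. Its \textbf{relative weight} is its weight divided by that of $\eta$. Let $\mu(x,\eta)$ be the total relative weight of the fillings that add exactly one color.

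\begin{claim}\label{cl:fill}
Let $\mu=\mu(x,\eta)$. The fillings that add at most $K$ colors have total relative weight at most $(1+\mu)^K$. If $\mu>h$, then the fillings that add $s$ colors have total relative weight at least $\mu^{s/2}$.
\end{claim}

\begin{claimproof}
Each labeled color added in a filling could also be added on its own. So the first total is at most $\sum_{i\le K}\mu^i/i!\le(1+\mu)^K$.

Now let $\mu>h$. As $|N_H(x)|\le\Delta$, the labels of depth greater than $J$ contribute at most $\Delta\sum_{j>J}\Delta^{-j/J}\le1\le\mu/2$ to $\mu$. There are at most $2s^J$ other labels, so one of them, say $I$ of depth $j$, contributes at least $\mu/(4s^J)$. The set $N_H(x)$ contains at most two colors of each $X_u$. Hence there is a partial transversal $Y\subseteq N_H(x)$ such that each color of $Y$ can be added to $\eta$ with label $I$, and
\[
\gamma^j|Y|\ge\frac{\mu}{8s^J}.
\]
By \eqref{eq:par} we have $|Y|\ge r$, and clearly $\omega(H[Y])\le\omega(D)\le\omega_1$. By Proposition~\ref{prop:ramsey}, the set $Y$ has at least $(|Y|/r)^s$ acyclic subsets of size $s$.

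For each such subset, assign the $s$ labels of depth $j+1$ inside $I$ to its colors, following a topological order. This yields a filling of relative weight $\gamma^{(j+1)s}$. By \eqref{eq:par}, these fillings have total relative weight at least
\[
\left(\frac{\gamma\mu}{8s^Jr}\right)^s=\left(\frac{\mu}{8s^{J+1}r\,h^{1/5}}\right)^s\ge\left(\frac{\mu}{h^{1/2}}\right)^s\ge\mu^{s/2}.\qedhere
\]
\end{claimproof}

\begin{claim}\label{cl:E1}
The probability of {\upshape(E1)} is at most $3\Delta^{-5}$.
\end{claim}

\begin{claimproof}
For a state $\xi$ with color set $T$ and for $x\in X_v$, let $\xi^x$ be the state obtained by deleting the colors in $N_H(x)$. Call $x$ \textbf{light} if $|T\cap N_H(x)|\le K$, and \textbf{exceptional} if it is light and $\mu(x,\xi^x)>h$.

Given $\xi^x=\eta$, the state $\xi$ is a random filling of $(x,\eta)$. If $\mu=\mu(x,\eta)>h$, then Claim~\ref{cl:fill} shows that $x$ is light with probability at most
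\[
(1+\mu)^K\mu^{-s/2}\le\mu^{-123K}\le\Delta^{-123/20}.
\]
Hence, with probability at least $1-\Delta^{-5}$, no color of $X_v$ is exceptional. Moreover, we have $\sum_{x\in X_v}|T\cap N_H(x)|\le d_D(v)\le kK/4$, so in every state at least $3k/4$ colors of $X_v$ are light.

Let $p_i$ be the probability that $X_v$ has at most $i$ free colors. Consider the pairs $(\xi,x)$ such that $X_v$ has at most $i$ free colors in $\xi$, and $x\in X_v$ is light but not exceptional. If each pair is counted with the probability of $\xi$, their total is at least $\frac{3k}4(p_i-\Delta^{-5})$.

For such a pair let $\eta=\xi^x$. Deleting a color frees at most two colors of $X_v$. So $X_v$ has at most $i+2K$ free colors in $\eta$, and $x$ is one of them. Since $\mu(x,\eta)\le h$, Claim~\ref{cl:fill} shows that the states $\xi$ leading to a given pair $(\eta,x)$ have total relative weight at most $(1+h)^K\le h^{2K}=\Delta^{1/10}$. Consequently,
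\[
\frac{3k}4\,(p_i-\Delta^{-5})\le\Delta^{1/10}(i+2K)\,p_{i+2K}.
\]
If $i+2K\le2\ell$, then this gives $p_i\le\Delta^{-5}+\Delta^{-1/4}p_{i+2K}$, because $k\ge\Delta^{24/25}$. Applying the last inequality twenty times, starting with $i=\ell$, we get $p_\ell\le2\Delta^{-5}+\Delta^{-5}$.
\end{claimproof}

\begin{claim}\label{cl:E2}
The probability of {\upshape(E2)} is at most $\Delta^{-5}$.
\end{claim}

\begin{claimproof}
Fix a set $U$ of $t$ neighbors of $v$. Take a state in which each vertex of $U$ is blank and has at least $\ell$ free colors. There are at least $(\ell-2t)^t\ge(\ell/2)^t$ ways to choose pairwise non-adjacent free colors for the vertices of $U$. Adding them with the label $[0,1)$ gives a state of the same weight, from which the original state can be recovered. So the states in question have probability at most $(2/\ell)^t$. Summing over $U$, we obtain the bound
\[
\binom\Delta t\left(\frac2\ell\right)^t\le\left(\frac{2e\Delta}{t\ell}\right)^t\le\Delta^{-5}.\qedhere
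\]
\end{claimproof}

The event $E_u$ depends only on the colors chosen at distance at most $2$ from $u$. If $u$ has distance at least $4$ from $v$, then $E_u$ is therefore determined by the part of the state on which we conditioned. By Claims~\ref{cl:E1} and~\ref{cl:E2}, the Local Lemma applies with $p=4\Delta^{-5}$ and $b=2\Delta^3$, where $B_v$ is the ball of radius $3$ around $v$. Hence there is a state in which no $E_v$ occurs, and Theorem~\ref{thm:dp} is proved. \qed

\section{Acyclic sets in digon-free digraphs}\label{sec:acyclic}

\subsection{An Inequality for Partition Functions}

This section is independent of the previous one. Its goal is the following result.

\begin{theorem}\label{thm:acyclic}
Let $d>1$ be a real number, and let $D$ be a digon-free digraph with $n$ vertices and at most $dn$ arcs. Then
\[
\alpha(D)\ge\frac{n\log d}{18\,d}.
\]
\end{theorem}

The order of magnitude is best possible. Erd\H{o}s and Moser \cite{EM} showed that there are tournaments of order $m$ with $\alpha\le2\log_2m+1$, and one may take disjoint copies of these.

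Here is the plan. We start with random vertex sets in which each arc pays a constant penalty, and then reveal a linear order of the chosen vertices one binary digit at a time. A digit makes some arcs point forward, and these need no penalty. Some other arcs point backward, and we have to forbid them. The next proposition shows that forbidding them costs less than the forward arcs have saved.

An \textbf{interaction} on a finite set $S$ is a symmetric function $g:S\times S\to[0,1]$. For $\lambda>0$ its \textbf{partition function} is
\[
Z(g,\lambda)=\sum_{m\ge0}\frac{\lambda^m}{m!}\sum_{\bx\in S^m}\Pi_g(\bx),
\qquad\text{where}\quad
\Pi_g(\bx)=\prod_{1\le i<j\le m}\bigl(1-g(x_i,x_j)\bigr).
\]
The entries of $\bx=(x_1,\ldots,x_m)$ need not be distinct. The series is dominated by that of $e^{\lambda|S|}$, which justifies the rearrangements and the termwise differentiation below.

\begin{proposition}\label{prop:flow}
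Let $g$ be an interaction on $S$, and let $R$ be a real positive semidefinite matrix indexed by $S$ whose diagonal entries are $1$. For $\tau\ge0$ put $g_\tau(y,z)=g(y,z)e^{-\tau R(y,z)}$. If $g_\tau$ is an interaction, then
\[
Z(g_\tau,\lambda e^{\tau/2})\ge Z(g,\lambda)\qquad\text{for all }\lambda>0 .
\]
\end{proposition}

The proof rests on two known identities for Gibbs point processes. They are the Georgii--Nguyen--Zessin formula \cite{NZ} and the formula for the variance of an innovation, see Baddeley, M{\o}ller and Pakes \cite{BMP}. We derive both in our finite setting, as \eqref{eq:gnz} and \eqref{eq:var}.

\begin{proof}
For the moment let $g$ and $\lambda$ be arbitrary. Choose a random sequence $\bx$, of random length $M$, where a sequence of length $m$ has probability $\lambda^m\Pi_g(\bx)/(m!\,Z(g,\lambda))$. For $y\in S$ put
\[
w_\bx(y)=\lambda\prod_i\bigl(1-g(x_i,y)\bigr).
\]
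Write $\bx^i$ for $\bx$ without its $i$th entry, and $(\bx,y)$ for $\bx$ with $y$ appended. Let $F(y,\bx)$ be symmetric in the entries of $\bx$ and bounded by a polynomial in the length of $\bx$. Then
\begin{equation}\label{eq:gnz}
\E\sum_{i=1}^MF(x_i,\bx^i)=\E\sum_{y\in S}w_\bx(y)F(y,\bx),
\end{equation}
because both sides are equal to
\[
\frac1{Z(g,\lambda)}\sum_{m\ge0}\frac{\lambda^{m+1}}{m!}\sum_{\bx\in S^m}\sum_{y\in S}\Pi_g\bigl((\bx,y)\bigr)F(y,\bx).
\]

For a function $f:S\to\mathbb R$ let $A=\sum_if(x_i)$ and $B=\sum_yf(y)w_\bx(y)$, and put
\[
Q=\E\sum_{y,z\in S}f(y)f(z)\,w_\bx(y)w_\bx(z)\bigl(1-g(y,z)\bigr).
\]
Observe that $w_{(\bx,y)}(z)=w_\bx(z)(1-g(y,z))$. Thus one application of \eqref{eq:gnz} gives $\E(AB)=Q$, and two applications give $\E\sum_{i\ne j}f(x_i)f(x_j)=Q$. Therefore
\begin{equation}\label{eq:var}
0\le\E(A-B)^2=\E\sum_if(x_i)^2+\E\sum_{y,z\in S}f(y)f(z)\,g(y,z)\,w_\bx(y)w_\bx(z).
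\end{equation}
The matrix $R$ is a sum of matrices of the form $(f(y)f(z))_{y,z}$, and its diagonal entries are $1$. Adding the corresponding inequalities \eqref{eq:var}, we obtain
\begin{equation}\label{eq:psd}
\E M+\E\sum_{y,z\in S}R(y,z)\,g(y,z)\,w_\bx(y)w_\bx(z)\ge0.
\end{equation}

Now let $0\le\sigma\le\tau$. Each value of $g_\sigma$ lies between the corresponding values of $g$ and $g_\tau$, so $g_\sigma$ is an interaction. Let $\lambda_\sigma=\lambda e^{\sigma/2}$ and $Z_\sigma=Z(g_\sigma,\lambda_\sigma)$. The derivative of $\lambda_\sigma^m$ with respect to $\sigma$ is $\frac m2\lambda_\sigma^m$, and that of $1-g_\sigma(y,z)$ is $R(y,z)g_\sigma(y,z)$. By symmetry, the $\binom m2$ factors of $\Pi_{g_\sigma}$ contribute equally, and so
\[
\frac{d}{d\sigma}Z_\sigma=\frac{Z_\sigma}2\left(\E M+\E\sum_{y,z\in S}R(y,z)\,g_\sigma(y,z)\,w_\bx(y)w_\bx(z)\right),
\]
where $\E$ and $w_\bx$ refer to $g_\sigma$ and $\lambda_\sigma$. By \eqref{eq:psd} this is non-negative. Hence $Z_\tau\ge Z_0$.
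\end{proof}

\subsection{Proof of Theorem~\ref{thm:acyclic}}

Starting from $\theta_0=3$ and $\lambda_0=1/2$, define recursively
\[
t_j=\tfrac43\theta_j,\qquad
\beta_j=1-e^{-t_j},\qquad
\theta_{j+1}=-\log(1-\beta_j^2),\qquad
\lambda_{j+1}=\lambda_j/\sqrt{\beta_j}.
\]
Since $1-\beta_j^2\le2e^{-t_j}$, we have $\theta_{j+1}\ge\frac43\theta_j-\log2$. By induction, $\theta_j\ge3+j/4$ and $t_j\ge4+j/3$. It follows that $\log(\lambda_j/\lambda_0)\le\sum_{i\ge0}e^{-t_i}<1/10$. Thus
\begin{equation}\label{eq:theta}
\theta_j\to\infty,\qquad\text{and}\qquad\lambda_j<\log2\quad\text{for all }j .
\end{equation}

Let $S_j=V(D)\times\{0,1,\ldots,2^j-1\}$. We call the second coordinate of an element its \textbf{position}. Define an interaction $g_j$ on $S_j$ as follows. If $uv\in A(D)$, then
\[
g_j\bigl((u,a),(v,b)\bigr)=g_j\bigl((v,b),(u,a)\bigr)=
\begin{cases}
0&\text{if }a<b,\\
1-e^{-\theta_j}&\text{if }a=b,\\
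1&\text{if }a>b.
\end{cases}
\]
All other values of $g_j$ are $0$. This definition is consistent because $D$ has no digon. Put $Z_j=Z(g_j,2^{-j}\lambda_j)$.

\begin{claim}\label{cl:mono}
$Z_{j+1}\ge Z_j$ for all $j\ge0$.
\end{claim}

\begin{claimproof}
Call two positions $a,b\in\{0,\ldots,2^{j+1}-1\}$ \textbf{related} if $\lfloor a/2\rfloor=\lfloor b/2\rfloor$. Let $g^*$ be the interaction on $S_{j+1}$ that takes the value $\beta_j$ on the pairs $\{(u,a),(v,b)\}$ for which $uv\in A(D)$, the positions $a,b$ are related, and $a\ge b$. On all other pairs let $g^*$ agree with $g_{j+1}$. We first show that
\begin{equation}\label{eq:jensen}
Z(g^*,2^{-j-1}\lambda_j)\ge Z_j .
\end{equation}

Take $\bx\in S_j^m$ with $\Pi_{g_j}(\bx)>0$. Then $\Pi_{g_j}(\bx)=e^{-\theta_jq}$, where $q$ is the number of pairs of entries that have adjacent vertices and equal positions. Obtain a random $\bx^*\in S_{j+1}^m$ by replacing the position $a$ of each entry by $2a$ or $2a+1$, independently and uniformly. Each of the $q$ pairs contributes the factor $1$ to $\Pi_{g^*}(\bx^*)$ with probability $1/4$, and the factor $e^{-t_j}$ otherwise. All other pairs contribute $1$. By Jensen's inequality,
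\[
\E\,\Pi_{g^*}(\bx^*)\ge e^{-\frac34t_jq}=\Pi_{g_j}(\bx).
\]
Every sequence in $S_{j+1}^m$ arises from exactly one sequence in $S_j^m$, and it does so with probability $2^{-m}$. Summing over $\bx$ gives \eqref{eq:jensen}.

Next let $R((u,a),(v,b))=(-1)^{a+b}$ if $a$ and $b$ are related, and let this entry be $0$ otherwise. The matrix $R$ is block diagonal, each block is positive semidefinite of rank one, and the diagonal entries are $1$. Choose $\tau>0$ with $e^{-\tau}=\beta_j$, and multiply $g^*$ entrywise by $e^{-\tau R}$. Only the values $\beta_j$ introduced above change. For equal positions they become $\beta_j^2=1-e^{-\theta_{j+1}}$, and for distinct related positions they become $1$. So the resulting interaction is $g_{j+1}$. As $\lambda_je^{\tau/2}=\lambda_{j+1}$, Proposition~\ref{prop:flow} yields $Z_{j+1}\ge Z(g^*,2^{-j-1}\lambda_j)$. Together with \eqref{eq:jensen} this proves the claim.
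\end{claimproof}

Let $N$ denote the number of acyclic sets of $D$, including the empty set.

\begin{claim}\label{cl:count}
$N\ge Z_0$.
\end{claim}

\begin{claimproof}
Let $\bx\in S_j^m$, and let $I\subseteq V(D)$ be the set of vertices that occur in $\bx$. Positions cannot increase strictly along a directed cycle. So $\Pi_{g_j}(\bx)\le e^{-\theta_j}$ unless $I$ is acyclic. For a fixed set $I$, the sum of $(2^{-j}\lambda_j)^m/m!$ over all sequences, of any length $m$, with vertex set $I$ is $(e^{\lambda_j}-1)^{|I|}$. By \eqref{eq:theta} this is at most $1$. Using Claim~\ref{cl:mono}, we conclude that
\[
Z_0\le Z_j\le N+2^ne^{-\theta_j}.
\]
Now let $j$ tend to infinity.
\end{claimproof}

What remains is the standard mean-field estimate for $Z_0$. A function of the same shape, entropy minus edge weight, is the potential used for clique-free graphs in \cite{OA1}.

Let $p=\log d/(6d)$, so that $0<p<1$. Let $\bx$ consist of $M$ independent uniform vertices of $D$, where $M$ has the Poisson distribution with mean $pn$. Let $q$ be the number of pairs of entries of $\bx$ that are adjacent in $D$. Then $\E q=p^2|A(D)|\le p^2dn$. A given sequence of length $m$ has probability $e^{-pn}p^m/m!$, so Jensen's inequality gives
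\[
Z_0=e^{pn}\,\E\bigl[(2p)^{-M}e^{-3q}\bigr]\ge\exp\Bigl(pn+pn\log\frac1{2p}-3p^2dn\Bigr).
\]
On the other hand,
\[
N\le p^{-\alpha(D)}\sum_{I\subseteq V(D)}p^{|I|}\le p^{-\alpha(D)}e^{pn}.
\]
By Claim~\ref{cl:count} it follows that
\[
\alpha(D)\ge pn\,\frac{\log(1/(2p))-3pd}{\log(1/p)}
=\frac{n\log d}{6d}\cdot\frac{\log(3\sqrt d/\log d)}{\log(6d/\log d)} .
\]
The last fraction is at least $1/3$, since this amounts to $(\log d)^2\le\frac92\sqrt d$, which holds for all $d>1$. This proves Theorem~\ref{thm:acyclic}. \qed

\section{Concluding Remarks}

Theorem~\ref{thm:acyclic} refers only to the average degree, and this allows us to pass from one acyclic set to colorings. We first show that the fractional chromatic number of a digon-free digraph of maximum total degree $\Delta$ is at most $36\Delta/\log\Delta$.

\begin{corollary}\label{cor:frac}
Let $\Delta\ge2$ and let $D$ be a digon-free digraph with $\Delta(D)\le\Delta$. Then there is a random acyclic set $I$ such that
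\[
\Prob(v\in I)\ge\frac{\log\Delta}{36\Delta}\qquad\text{for all }v\in V(D).
\]
\end{corollary}

\begin{proof}
By linear programming duality it suffices to find, for any non-negative vertex weights, an acyclic set that carries at least a fraction $\log\Delta/(36\Delta)$ of the total weight. Delete the vertices of weight $0$, scale the other weights to be at least $1$, and round them down to powers of two. This loses a factor of at most $2$. Let $2^{j(v)}$ be the new weight of $v$, and let $W$ be the new total weight.

Define a digraph $D'$ whose vertices are the pairs $(v,a)$, where $a$ is a binary word of length $j(v)$. There is an arc from $(u,a)$ to $(v,b)$ if $uv\in A(D)$ and one of the words $a,b$ is a prefix of the other. Then $D'$ is digon-free and has $W$ vertices. Its number of arcs is
\[
\sum_{uv\in A(D)}\max\{2^{j(u)},2^{j(v)}\}\le\Delta W .
\]
By Theorem~\ref{thm:acyclic}, $D'$ has an acyclic set $I'$ of size at least $W\log\Delta/(18\Delta)$.

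Choose a uniformly random binary word $z$ of length $\max_vj(v)$. Let $I$ consist of the vertices $v$ for which $(v,a)\in I'$, where $a$ is the prefix of $z$ of length $j(v)$. Then $D[I]$ is isomorphic to a subdigraph of $D'[I']$, so $I$ is acyclic. The expected weight of $I$ is $|I'|$, and some outcome is at least this large.
\end{proof}

Next we round the fractional coloring by sampling the color classes independently. This is a familiar method; a recent instance, with a similar dependence on the order, appears in Liu and Luo \cite{LL}. We use Talagrand's inequality in the form given in \cite[Section~2.2]{KP}. Let $Y$ be a non-negative integer random variable determined by independent trials, and let $c\ge1$ be an integer. Suppose that changing one trial changes $Y$ by at most $c$, and that $Y\ge i$ can always be certified by at most $i$ trials. Then, for all $t>126c\sqrt{\E Y}+344c^2$,
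\begin{equation}\label{eq:tal}
\Prob(|Y-\E Y|>t)\le4\exp\left(-\frac{t^2}{32c^2(\E Y+t)}\right).
\end{equation}

\begin{theorem}\label{thm:list}
There is an absolute constant $C$ such that the following holds for every $\varepsilon\in(0,1)$ and every $\Delta$ that is large enough in terms of $\varepsilon$. If $D$ is a digon-free digraph with $\Delta(D)\le\Delta$ and $|D|\le\exp(\Delta^{1-\varepsilon})$, then
\[
\chi(D)\le\chi_\ell(D)\le\frac{C\Delta}{\varepsilon\log\Delta}.
\]
\end{theorem}

\begin{proof}
Let $d=\lceil\Delta^{\varepsilon/3}\rceil$. The main step halves the maximum degree.

\begin{claim}\label{cl:half}
Let $\Delta/\log\Delta\le\Delta'\le\Delta$, and let $F$ be an induced subdigraph of $D$ with $\Delta(F)\le\Delta'$. Suppose that each vertex of $F$ has a list of at least $288\Delta'/\log d$ colors. Then some vertices of $F$ can be colored from their lists, with acyclic color classes, so that every vertex has at most $\Delta'/2$ uncolored neighbors in $F$.
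\end{claim}

\begin{claimproof}
We construct a random acyclic set $I_c$ for each color $c$, independently for different colors. Put each vertex of $F$ into a set $W_c$ independently with probability $d/(2\Delta')$. Obtain $W_c'$ from $W_c$ by deleting $N_F(y)$ for every $y$ that has more than $d$ neighbors in $W_c$. Then every vertex of $F$ has at most $d$ neighbors in $W_c'$. By Chernoff's bound, a given vertex of $W_c$ is deleted with probability at most $\Delta e^{-d/10}\le1/2$. Now choose $I_c\subseteq W_c'$ by applying Corollary~\ref{cor:frac} to $F[W_c']$. For every vertex $v$ of $F$,
\[
\Prob(v\in I_c)\ge\frac{d}{4\Delta'}\cdot\frac{\log d}{36d}=\frac{\log d}{144\Delta'} .
\]

If the list of $v$ contains a color $c$ with $v\in I_c$, give $v$ one such color. Then $v$ stays uncolored with probability at most $e^{-2}<1/4$. Let $Y$ be the number of colored neighbors of a fixed vertex $y$. Changing one set $I_c$ changes $Y$ by at most $d$, and each colored neighbor is certified by one of these sets. Apply \eqref{eq:tal} with $t=\Delta'/4$. It shows that $y$ has more than $\Delta'/2$ uncolored neighbors with probability at most
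\[
4\exp\left(-\frac{\Delta'}{1024\,d^2}\right)<\exp(-\Delta^{1-\varepsilon})\le\frac1{|D|}.
\]
The claim follows from the union bound.
\end{claimproof}

Let $\Delta_i=2^{-i}\Delta$, and let $r$ be the least integer with $\Delta_r<\Delta/\log\Delta$. Put $m_i=\lceil288\Delta_i/\log d\rceil$ for $0\le i<r$, and put $m_r=\lceil\Delta/\log\Delta\rceil$. Every $m_i$ is at least $\Delta/(\log\Delta)^2$, and $m=m_0+\cdots+m_r=O(\Delta/(\varepsilon\log\Delta))$.

Suppose that all lists have size $2m$. Assign each color independently to one of $r+1$ groups, choosing group $i$ with probability $m_i/m$. A given list contains fewer than $m_i$ colors of group $i$ with probability at most $e^{-m_i/4}$. By the union bound, there is an assignment for which this never happens. For $i=0,\ldots,r-1$ in turn, apply Claim~\ref{cl:half} with $\Delta'=\Delta_i$ to the vertices that are still uncolored, using the colors of group $i$. The remaining vertices induce a digraph of maximum total degree less than $m_r$, and we color it greedily from group $r$.
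\end{proof}

The tournaments of Erd\H{o}s and Moser show that Corollary~\ref{cor:frac} and, for fixed $\varepsilon$, Theorem~\ref{thm:list} are sharp up to a constant factor.

Two gaps remain. The first is the bound on the order in Theorem~\ref{thm:list}, which is all that separates that theorem from Conjecture~\ref{conj:enl}. The random set of Corollary~\ref{cor:frac} comes from a global counting argument. We have no control over its long-range dependencies, and so we cannot replace the union bound by the Local Lemma. The second gap concerns DP-colorings. For digon-free digraphs, the bound of Theorem~\ref{thm:dp}(b) exceeds $\Delta/\log\Delta$ by a factor of order $\sqrt{\log\Delta\,\log\log\Delta}$. Both gaps would be closed by a positive answer to the following question: does every digon-free digraph $D$ with $\Dmin(D)\le\Delta$ satisfy $\chidp(D)=O(\Delta/\log\Delta)$?

\end{document}
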